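\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}\newcommand{\fg}{\mathfrak g}\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\rank}{rank}
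\DeclareMathOperator{\len}{len}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[The sharp dimension bound in Zimmer's conjecture]
{The sharp dimension bound in Zimmer's conjecture: roots as Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the non-volume-preserving case of Zimmer's conjecture for $C^{1+\text{H\"older}}$ actions of all lattices in all semisimple Lie groups with finite center whose simple factors have real rank at least two. We also prove the volume-preserving case for many groups, among them all higher-rank $\mathrm{SO}(p,q)$ and $\mathrm{SL}(n,\C)$ and all classical groups of real rank at least seven. The main step shows that every root of a projective factor is a fiberwise Lyapunov exponent, with multiplicity at least the dimension of its root space.
\end{abstract}
\maketitle

\section{Introduction and main results}

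\subsection{Motivation}
The following special case illustrates our results.

\begin{theorem}\label{sample}
Let $\Gamma$ be a lattice in $\mathrm{SO}^\circ(p,q)$, where $2\le p\le q$ and $p+q\ge7$. Let $M$ be a closed manifold, let $\kappa>0$, and let $\alpha\colon\Gamma\to\Diff^{1+\kappa}(M)$ be an action.
\begin{enumerate}
\item If $\dim M<p+q-2$, then $\alpha(\Gamma)$ is finite.
\item If $\dim M<p+q$ and $\alpha$ preserves a volume form, then $\alpha$ preserves a continuous Riemannian metric.
\end{enumerate}
\end{theorem}

The bound in (1) is sharp, since $\Gamma$ acts on the space of isotropic lines. The main theorem of Brown, Fisher and Hurtado \cite{BFH3} gives (1) for $p<q$ only when $\dim M<2p-1$, a bound that does not grow with $q$. Part (2) is new even for cocompact lattices in the split groups $\mathrm{SO}(n,n)$ and $\mathrm{SO}(n,n+1)$, where the last dimension was left open in \cite{BFH1}.

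\subsection{Critical dimensions and the conjecture}
Throughout, $G$ is a connected semisimple Lie group with finite center, and every simple factor $G_i$ of $G$ has real rank at least $2$. We fix a lattice $\Gamma\subset G$, a closed manifold $M$, and an action $\alpha\colon\Gamma\to\Diff^{1+\kappa}(M)$ with $0<\kappa\le1$.

Let $v(G)$ be the least codimension of a proper parabolic subgroup of $G$. Let $n(G)$ be the least dimension of a nontrivial real representation of its Lie algebra $\fg$; one always has $v(G)<n(G)$. Let $d(G)$ be the least dimension of a nontrivial homogeneous space of the compact form of $\fg\otimes\C$.

\begin{conjecture}[Zimmer]\label{conj}
The action $\alpha$ preserves a Riemannian metric in each of the following cases:
\begin{enumerate}
\item $\dim M<v(G)$;
\item $\dim M<n(G)$ and $\alpha$ preserves a volume form.
\end{enumerate}
If in addition $\dim M<d(G)$, then $\alpha(\Gamma)$ is finite.
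\end{conjecture}

\subsection{History and background}
Brown, Fisher and Hurtado \cite{BFH1,BFH2,BFH3} proved finiteness when $\dim M<r(G)$, and for volume-preserving actions when $\dim M\le r(G)$. The number $r(G)$, introduced by Brown, Rodriguez Hertz and Wang \cite{BRW1}, counts the roots outside a parabolic subgroup without multiplicity. It equals $v(G)$ for split groups. This settled (1) for split groups, and (2) for $\mathrm{SL}(n,\R)$ and $\mathrm{Sp}(2n,\R)$.

The best later result known to us is due to An, Brown and Zhang \cite{ABZ}. They prove (1) for complex groups, for $\mathrm{SL}(n,\mathbb H)$ with $n\ge5$, for $\mathrm{SO}^*(2n)$ with $n\ge14$, for $EII$, and for $\mathrm{SO}(p,q)$ and $\mathrm{SU}(p,q)$ with $q$ at most about $p^2/2$. For some of these groups they prove (2) in dimension $v(G)$. None of these results reaches a dimension above $v(G)$. In the real-analytic category, Rodriguez Hertz and Wang \cite{RW} have recently constructed homogeneous models, on open sets of full volume, for actions preserving an ergodic volume. We do not use their methods.

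\subsection{General results}

\begin{maintheorem}\label{A}
If $\dim M<v(G)$, then $\alpha$ preserves a continuous Riemannian metric. If also $\dim M<d(G)$, then $\alpha(\Gamma)$ is finite.
\end{maintheorem}

Thus Conjecture \ref{conj}(1) holds for every $G$. For the second part put
\[
w(G)=\min_i\bigl(v(G_i)+\rank_\R G_i\bigr)\ \ge\ v(G)+2 .
\]

\begin{maintheorem}\label{B}
If $\alpha$ preserves a volume form and $\dim M<\min\{n(G),w(G)\}$, then $\alpha$ preserves a continuous Riemannian metric. If also $\dim M<d(G)$, then $\alpha(\Gamma)$ is finite.
\end{maintheorem}

Thus the whole conjecture holds whenever $n(G)\le w(G)$. Appendix \ref{table} lists such groups. They include all split classical groups and all classical groups of real rank at least $7$. When $w(G)<n(G)$, we do not settle (2) in the range $w(G)\le\dim M<n(G)$. We also do not treat groups with infinite center, which \cite{BFH3} allows.

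\subsection{Main technical theorems}
Let $X=(G\times M)/\Gamma$ be the induced $G$-space; it fibers over $G/\Gamma$. Fix an Iwasawa decomposition $G=KAN$, let $P\supset AN$ be the minimal parabolic subgroup, and let $N^-$ be opposite to $N$. We view functionals on the Lie algebra of $A$ as additive functions on $A$. For a parabolic subgroup $Q\supset P$, let $\Sigma_Q$ be the set of restricted roots that are \emph{not} roots of $Q$. Let $N_Q^-\subset N^-$ be the corresponding unipotent group.

Call a Borel probability measure $\mu$ on $X$ \emph{$Q$-separated} if
\begin{itemize}
\item $\mu$ is $A$-invariant, $A$-ergodic, and projects to the Haar measure on $G/\Gamma$, and
\item some Borel set $S$ with $\mu(S)=1$ satisfies $gS\cap S=\emptyset$ for all $g\in N_Q^-\smallsetminus\{\1\}$.
\end{itemize}
For such $\mu$ the fiberwise tangent bundle has an Oseledets splitting $\bigoplus_\lambda E_\lambda$, indexed by linear functionals $\lambda$ on $A$; see \cite{BRW1}. We put $E_\lambda=0$ for all other functionals.

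\begin{maintheorem}\label{C}
If $\mu$ is $Q$-separated, then $\dim E_\beta\ge\dim\fg^\beta$ for every $\beta\in\Sigma_Q$.
\end{maintheorem}

List the exponents with multiplicity and delete $\dim\fg^\beta$ copies of each $\beta\in\Sigma_Q$. We call the remaining $\dim M-\dim G/Q$ functionals the \emph{extra exponents}.

\begin{maintheorem}\label{D}
Suppose $\alpha$ preserves a volume form and a measurable Riemannian metric defined almost everywhere for that volume. If $\mu$ is $Q$-separated, then every $\beta\in\Sigma_Q$ is a linear combination of the extra exponents.
\end{maintheorem}

\subsection{Proof of Theorems \ref{A} and \ref{B}}\

\smallskip\noindent\emph{Step 1: Reduction to $P$-invariant measures.}
We use the following theorem. It rests on \cite[Theorem D]{BFH3}, on strong property (T), and on the superrigidity theorems of Zimmer and Margulis.

\begin{theorem}[{\cite[Theorem 3.1]{ABZ}}]
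Suppose $\dim M<n(G)$ and every $P$-invariant Borel probability measure on $X$ is $G$-invariant. Then $\alpha$ preserves a continuous Riemannian metric. If also $\dim M<d(G)$, then $\alpha(\Gamma)$ is finite.
\end{theorem}

So it suffices to rule out a $P$-invariant, $P$-ergodic probability measure $\mu_0$ that is not $G$-invariant.

\smallskip\noindent\emph{Step 2: A separated measure.}
Fix an admissible bi-$K$-invariant probability measure on $G$. The map $\mu_0\mapsto\nu=\int_Kk_*\mu_0\,dk$ is an affine bijection from $P$-invariant to stationary probability measures (Furstenberg; see \cite[Theorem 1.4]{NZ1}). Hence $\nu$ is ergodic and not $G$-invariant. Also $\mu_0$ projects to the Haar measure, the only stationary measure on $G/\Gamma$.

By the theorem of Nevo and Zimmer \cite[Theorem 1]{NZ2}, every ergodic, non-invariant stationary $G$-space has a measurable equivariant map $\Pi$ onto some $G/Q$ with $P\subset Q\ne G$. We may take $Q$ maximal. We may also take $\Pi$ Borel and strictly equivariant on a $G$-invariant $\nu$-conull set \cite[Proposition B.5]{Z}, and this set is then $\mu_0$-conull. The measure $\Pi_*\mu_0$ is $P$-invariant, so it is the point mass at $\1Q$. Taking $S=\Pi^{-1}(\1Q)$, we see that almost every $A$-ergodic component of $\mu_0$ is $Q$-separated.

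\smallskip\noindent\emph{Step 3: Counting dimensions.}
Theorem \ref{C} gives $\dim M\ge\dim G/Q\ge v(G)$. This proves Theorem \ref{A}.

In the setting of Theorem \ref{B} we have $\dim M<n(G)$, so cocycle superrigidity provides an invariant measurable Riemannian metric \cite{Z,FM}. Let $G_i$ be the simple factor not contained in $Q$. The roots in $\Sigma_Q$ span a space of dimension $\rank_\R G_i$, because the root spaces of $\pm\Sigma_Q$ generate the Lie algebra of $G_i$. Theorem \ref{D} now gives $\dim M\ge\dim G/Q+\rank_\R G_i\ge w(G)$. This proves Theorem \ref{B}.\qed

\section{Outline of the proof and comparison with earlier work}

Fix $\beta\in\Sigma_Q$, a generic $a\in A$, and $b\in\ker\beta$. The stable manifolds of $a$ carry two filtrations. One comes from the root spaces of $N^-$, and the other from the fiberwise exponents. Separation forces all the entropy of the $\fg^\beta$-coordinate to be shared with the fiber coordinates. We show that, after conditioning on the ergodic components of $b$, a fiber coordinate can share entropy with the $\fg^\beta$-coordinate only if its exponent \emph{equals} $\beta$. Entropy is at most exponent times dimension, so Theorem \ref{C} follows.

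The non-resonance principle of \cite{BRW1} produces one exponent positively proportional to $\beta$. In \cite{ABZ} a second one is obtained when $\dim\fg^\beta\ge2$, by a measure rigidity argument on one-dimensional leaves. As there, we use the idea of Katok and Spatzier \cite{KS} that leafwise measures become homogeneous on the ergodic components of $b$. The obstacle in higher dimension is that $b$ need not act on the leaves with bounded distortion. We therefore work on conformal quotients of the leaves, as Einsiedler and Lindenstrauss do for toral automorphisms \cite{EL}.

Our quotients are not factors of the action, and they have no obvious leafwise measures. We study them by observing their coordinates through Gaussian noise, the device behind Eldan's stochastic localization \cite{El}. Shared entropy first yields a $b$-invariant norm; this is an entropy counterpart of Lindenstrauss's product lemma \cite{Li}. It then yields a canonical tangent measure, in the spirit of \cite{Ho}, to which the Katok--Spatzier argument applies.

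For Theorem \ref{D}, property (T) shows that the invariant metric can be chosen with exponential tails. If all extra exponents vanish at some $a$, then too many points shadow $\mu$-typical $a$-orbits for all of them to begin or end in those tails. So no root in $\Sigma_Q$ can be nonzero at $a$.

\section{Coordinates on stable manifolds}\label{coords}

In Sections \ref{coords}--\ref{proofC} we fix a $Q$-separated measure $\mu$. We discard invariant null sets without comment.

\subsection{The return cocycle}
Give $G$ a right-invariant metric. Let $\mathfrak F\subset G$ be a Borel fundamental domain on which $d(g,\1)=d(g\Gamma,\1\Gamma)$. Identify $X$ with $\mathfrak F\times M$. Then $g'[g,p]=[g'g\gamma^{-1},\alpha(\gamma)p]$ for a unique $\gamma=\gamma(g',g)$. By \cite{LMR},
\begin{equation}\label{len}
\len\gamma(g',g)\le C\bigl(1+d(g',\1)+d(g,\1)\bigr),
\end{equation}
and the right side is integrable over $g\in\mathfrak F$. The $C^{1+\kappa}$ norm of $\alpha(\gamma)$ is at most $Ce^{C\len\gamma}$.

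Given $a\in A$ and $x=[g,p]$, write $f^n=\alpha(\gamma(a^n,g))$ and $f_n=f^{n+1}\circ(f^n)^{-1}$. By the ergodic theorem, for almost every $g$ we have $\|f_n\|_{C^{1+\kappa}}\le e^{o(n)}$, and $(f^n)^{-1}$ is $e^{O(n)}$-Lipschitz.

\subsection{A compact extension}
For each exponent $\lambda$, consider the complete flags of $E_\lambda(x)\otimes\C$ together with a Hermitian norm on each successive quotient, where norms are taken modulo multiplication by $e^\Z$. These data form a compact homogeneous space $Y_\lambda$ of $\mathrm{GL}(\dim E_\lambda,\C)$. Scalars act through a compact group, so a matrix $B$ acts with Lipschitz constant at most $C(\|B\|\|B^{-1}\|)^C$.

Let $\widehat X\to X$ be the associated bundle with fiber $Y=\prod_\lambda Y_\lambda$. Since $A$ is abelian, $\mu$ has an $A$-invariant ergodic lift $\widehat\mu$ to $\widehat X$. All elements of $A$ outside countably many hyperplanes act ergodically \cite{PS}. Fix an ergodic element $a$ in the open positive chamber, at which distinct functionals among the exponents, the roots and $0$ take distinct values. Write $T$ for the action of $a$, on these spaces and on all bundles over them.

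\subsection{Stable manifolds}
For almost every $x=[g,p]$, the stable manifold of $T$ in $X$ is
\[
W^s(x)=\{[\bar ng,p']:\ \bar n\in N^-,\ d(f^np,f^np')\to0\text{ exponentially}\}.
\]
Since $g\Gamma$ is recurrent, a point $y\in W^s(x)$ determines $\bar n=\bar n(x,y)$ and $p'$. The next result is due to Ledrappier and Young \cite{LY}. For its validity on the non-compact $C^{1+\kappa}$ space $X$, see \cite{BRW2,BRW1,Br}.

\begin{proposition}\label{LY}
There is a measurable partition $\xi$ of $(X,\mu)$ such that, with $\xi_n=T^n\xi$:
\begin{enumerate}
\item $\xi_n$ increases to the partition into points as $n\to+\infty$;
\item $\xi(x)$ is a relatively compact neighborhood of $x$ in $W^s(x)$, and each compact subset of $W^s(x)$ lies in $\xi_{-n}(x)$ for all large $n$;
\item $H(\xi_1\mid\xi)=h_\mu(T)<\infty$.
\end{enumerate}
\end{proposition}

Embed $M$ in a Euclidean space. The \emph{rate} of a sequence of vectors $(w_n)$ is $\limsup\frac1n\log|w_n|$. Let $r(x,y)<0$ be the rate of $f^np'-f^np$. The first part of the next lemma is the usual flat connection along stable manifolds, going back to Ruelle \cite{Ru}.

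\begin{lemma}\label{leading}
Let $x$ and $y\in W^s(x)$ be regular points, and let $\lambda$ be an exponent.
\begin{enumerate}
\item For $v\in E_\lambda(y)$ there is a unique $H_{y,x}v\in E_\lambda(x)$ such that $D_{p'}f^nv-D_pf^nH_{y,x}v$ has rate less than $\lambda(a)$.
\item Either $p'=p$, or $r(x,y)$ is the value of an exponent at $a$. If $r(x,y)\le\lambda(a)$, there is a unique $\ell_\lambda(x,y)\in E_\lambda(x)$ such that $f^np'-f^np-D_pf^n\ell_\lambda(x,y)$ has rate less than $\lambda(a)$. It is zero exactly when $r(x,y)<\lambda(a)$.
\end{enumerate}
The objects $r,H,\ell_\lambda$ are $A$-equivariant. Moreover $H_{y,x}H_{z,y}=H_{z,x}$ and $\ell_\lambda(x,z)=\ell_\lambda(x,y)+H_{y,x}\ell_\lambda(y,z)$.
\end{lemma}

\begin{proof}
We may assume $p'\ne p$ and $v\ne0$. Then $r(x,y)$ is finite, by the Lipschitz bound on $(f^n)^{-1}$. Let $\tilde w_n$ be either $D_{p'}f^nv$ or $f^np'-f^np$, and let $s$ be its rate. Let $w_n$ be the orthogonal projection of $\tilde w_n$ to $T_{f^np}M$. By Taylor's formula, $\tilde w_n-w_n$ and $w_{n+1}-Df_nw_n$ have rate at most $s+\kappa r(x,y)<s$. Choose $s'<s$ above this number, with no value $\nu(a)$ of an exponent $\nu$ in $[s',s)$.

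Split $w_n=\sum w_n^\nu$ into Oseledets components; the projections grow subexponentially. If $\nu(a)<s'$, summing the errors up to time $n$ shows that $w_n^\nu$ has rate at most $s'$. If $\nu(a)\ge s$, then $(Df^n)^{-1}w_n^\nu$ converges to some $v^\nu$, and summing the errors after time $n$ shows that $w_n^\nu-Df^nv^\nu$ has rate at most $s'$. As $w_n$ has rate $s$, we get $v^\nu=0$ for $\nu(a)>s$, and $v^\nu\ne0$ for one $\nu$ with $\nu(a)=s$. This gives existence in (1) and (2). Uniqueness holds because nonzero vectors of $E_\lambda$ have rate exactly $\lambda(a)$.

Suppose we use the maps $f^n$ of another point of $W^s(x)$, or apply an element of $A$. By \eqref{len}, this changes the coordinates at time $n$ by some $\alpha(\gamma_n)$ with $\len\gamma_n=o(n)$. The defining conditions are insensitive to such changes. The last assertions therefore follow from uniqueness.
\end{proof}

\section{Entropy of laminations}

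\subsection{Laminations}
From now on $x,y$ denote points of $\widehat X$, and we pull $\xi_n$ back to $\widehat X$. Declare $(x,y)\in\cW$ if their images lie on one stable manifold and $H_{y,x}$ carries the flags and norm classes of $y$ to those of $x$.

A \emph{lamination} is a $T$-invariant Borel equivalence relation $\cL\subset\cW$ for which the sets $\xi_n(x)\cap\cL(x)$ form measurable partitions $\xi_n^\cL$. Put $\xi^\cL=\xi_0^\cL$ and
\[
h(\cL)=H(\xi_1\mid\xi^\cL),\qquad\text{so that}\qquad H(\xi_n\mid\xi^\cL)=nh(\cL)\quad(n\ge0).
\]
The partitions $\xi_n^\cL$ increase to the partition into points. A \emph{factor} is a $T$-invariant $\sigma$-algebra $\cZ$, and $h(\cZ)$ is the entropy of $T$ on it. We write $\cL\vee\cZ$ for the lamination of pairs in $\cL$ with the same image in the factor. We often use a measurable choice of a base point in each atom of a partition.

The following is a form of Ledrappier's invariance principle \cite{Le}.

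\begin{lemma}\label{full}
$h(\cW)=h_\mu(T)=h_{\widehat\mu}(T)$.
\end{lemma}

\begin{proof}
Choose bases of the $E_\lambda$ at the base point of each atom of $\xi$, and transport them by $H$. This identifies $\widehat X$ with $X\times Y$, and $\xi^\cW$ is generated by $\xi$ and the $Y$-coordinate. For $k\ge0$, the map $T^{-k}$ acts on $Y$ by matrices that are constant on the atoms of $\xi_k$. Fix $\delta>0$. Each $E_\lambda$ has a single exponent, so these matrices are $e^{\delta n/2}$-Lipschitz on $Y$ with probability $1-o(1)$, uniformly in $0\le k\le n$.

Let $\cD_n$ be a partition of $Y$ into $O(e^{\delta n\dim Y})$ sets of diameter at most $e^{-\delta n}$. Let $\cQ$ be a finite partition of $Y$ with $\widehat\mu$-null boundaries. Then $\xi_k\vee\cD_n$ determines $T^k\cQ$ with probability $1-o(1)$. Hence $H(T^k\cQ\mid\xi_k\vee\cD_n)=o(1)$, uniformly in $0\le k\le n$. It follows that
\[
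nh_\mu(T)\le H(\cD_n)+\sum_{k<n}H(\xi_{k+1}\mid\xi_k\vee\cD_n)
\le\delta n\dim Y+nH(\xi_1\mid\xi\vee\cQ)+o(n).
\]
It also follows that $\bigvee_{k<n}T^k\cQ$ has entropy at most $\delta n\dim Y+o(n)$ relative to $X$. Let $\delta\to0$ and refine $\cQ$. The first bound gives $h_\mu(T)\le h(\cW)$, and the reverse inequality is trivial. The second gives $h_{\widehat\mu}(T)=h_\mu(T)$.
\end{proof}

\begin{lemma}\label{factor}
For every lamination $\cL$ and factor $\cZ$,
\[
h(\cL)-h(\cZ)\le h(\cL\vee\cZ)\le h(\cL),\qquad h(\cW\vee\cZ)=h_{\widehat\mu}(T)-h(\cZ).
\]
\end{lemma}

\begin{proof}
For a finite $\cZ$-measurable partition $\cQ$ we have
\[
nh(\cL)\le H\Bigl(\bigvee_{0\le k<n}T^k\cQ\Bigr)+nH(\xi_1\mid\xi^\cL\vee\cQ).
\]
Dividing by $n$ and refining $\cQ$ gives the first inequality. The second is trivial. If $\cQ$ is finite and coarser than $\xi_1$, then $T^{-k}\cQ$ is coarser than $\xi$ for $k\ge1$. So $H(\cQ\mid\xi\vee\cZ)\le h_{\widehat\mu}(T\mid\cZ)$, whence $h(\cW\vee\cZ)\le h_{\widehat\mu}(T)-h(\cZ)$. The first inequality and Lemma \ref{full} give equality.
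\end{proof}

\subsection{Two filtrations}\label{grid}
Fix $\beta\in\Sigma_Q$. Every simple factor has rank at least $2$, so we may choose $b\in A$ with $\beta(b)=0$ and with nontrivial component in each simple factor. By Moore's theorem, $b$ is ergodic on $G/\Gamma$. Let $\cE$ be the factor of $b$-invariant subsets of $\widehat X$, and let $\cF$ be the factor $G/\Gamma$. By the ergodic theorem for $b$, these factors are independent.

Enumerate the negative roots as $\beta_1,\dots,\beta_I$, with those in $\Sigma_Q$ first. Within each of the two groups, use decreasing absolute height. Then $\fg^{\beta_1}\oplus\dots\oplus\fg^{\beta_i}$ is the Lie algebra of a normal subgroup $N_i$ of $N^-$, and $N_i/N_{i-1}$ is the vector group $\fg^{\beta_i}$. Here $N_0=\{\1\}$.

For each exponent with $\lambda(a)<0$, intersect the flag at $x$ with the real space $E_\lambda(x)$. List all strict inclusions between consecutive subspaces as $V_j'\subsetneq V_j''\subset E_{\lambda_j}$, for $1\le j\le J$. Order them by increasing $\lambda_j(a)$, and then by inclusion. The quotient $V_j=V_j''/V_j'$ embeds in a successive quotient of the complex flag. It therefore carries a Euclidean norm modulo $e^\Z$, which is preserved by $A$ and, along $\cW$, by $H$.

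Let $\cL_{i,j}$ consist of the pairs $(x,y)\in\cW\vee\cE$ such that
\[
\bar n(x,y)\in N_i,\qquad r(x,y)\le\lambda_j(a),\qquad \ell_{\lambda_j}(x,y)\in V_j''(x).
\]
For $j=0$, replace the last two conditions by $r(x,y)=-\infty$. By Lemma \ref{leading} these are equivalence relations, invariant under $T$ and $b$. On $\cL_{i,j}$ we have the equivariant additive cocycles
\[
u(x,y)=\bar n(x,y)\bmod N_{i-1}\in\fg^{\beta_i},\qquad
\ell(x,y)=\ell_{\lambda_j}(x,y)\bmod V_j'\in V_j(x).
\]
Their kernels are $\cL_{i-1,j}$ and $\cL_{i,j-1}$. On an atom with base point $x_0$, the classes of the kernels are the level sets of $u(x_0,\cdot)$ and $\ell(x_0,\cdot)$. Starting from $\cL_{I,J}=\cW\vee\cE$, we see by induction that every $\cL_{i,j}$ is a lamination.

Write $h_{i,j}=h(\cL_{i,j})$. Since $\cL_{0,J}=\cW\vee\cE\vee\cF$, Lemma \ref{factor} and independence give
\begin{equation}\label{top}
h_{I,J}-h_{0,J}=h(\cF)=\sum_{i=1}^I|\beta_i(a)|\dim\fg^{\beta_i}.
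\end{equation}

\subsection{Adapted norms}
Fix $i,j\ge1$, and put
\[
U=\fg^{\beta_i},\qquad\rho=|\beta_i(a)|,\qquad V=V_j,\qquad\chi=|\lambda_j(a)|.
\]
Fix a Euclidean norm on $U$. By a \emph{norm} on $V$ we mean a measurable field $q$ of norms in the conformal class found above. The map $T\colon V(x)\to V(Tx)$ multiplies $q$ by a number $e^{-\tau_q(x)}$. We call $q$ \emph{adapted} if $\chi/2\le\tau_q\le2\chi$. In that case $\int\tau_q\,d\widehat\mu=\chi$. We call $q$ \emph{parallel} along $\cL$ if $H_{y,x}$ is a $q$-isometry for $(x,y)\in\cL$.

\begin{lemma}\label{norms}\
\begin{enumerate}
\item If $\tau_q$ is constant on the classes of a lamination $\cL$, then $q$ is parallel along $\cL$.
\item For each $\epsilon>0$ there are a factor $\cZ_0$ with $h(\cZ_0)<\epsilon$ and an adapted norm that is parallel along $\cW\vee\cZ_0$.
\item If there is a $b$-invariant norm, there is one that is adapted and parallel along $\cW\vee\cE$.
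\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c(x,y)$ be the logarithm of the dilation of $H_{y,x}$. By hypothesis $c(Tx,Ty)=c(x,y)$. On atoms of $\xi^\cL$ we can write $c(x,y)=\Phi(y)-\Phi(x)$ with $\Phi$ measurable. If $x,y$ are conditionally independent given $\xi^\cL$, then $T^nx,T^ny$ are conditionally independent given $\xi_n^\cL$. So $\Phi(T^ny)-\Phi(T^nx)\to0$ in probability. Thus $\Phi$ is essentially constant on atoms, and $c=0$ on $\cL$ by Proposition \ref{LY}(2).

(2) A Lyapunov norm on $E_{\lambda_j}\otimes\C$ induces a norm $q_0$ on $V$ with $|\tau_{q_0}-\chi|\le\chi/4$. Choose $q_1$ in the distinguished class modulo $e^\Z$ with $q_0\le q_1<eq_0$. Then $\tau_{q_1}$ is integer-valued, and its ergodic sums are within $1$ of those of $\tau_{q_0}$.

For large $m$, take a set whose first return times lie in $[m,2m]$. Let $q=q_1$ on this set. Along each excursion from it, let $\tau_q$ be the average of $\tau_{q_1}$ over the excursion. This defines an adapted norm. Let $\cZ_0$ be generated by the partition that records whether an excursion starts at $x$ and, if so, its length and its sum. This partition has $O(m^2)$ elements, one of measure at least $1-1/m$. So $h(\cZ_0)=O(m^{-1}\log m)$. As $\tau_q$ is $\cZ_0$-measurable, (1) applies.

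(3) Let $q=e^\theta q_0$ be $b$-invariant. Multiplying by an $\cE$-measurable function, we may assume that the lower conditional median of $\theta$ given $\cE$ is $0$. The function $\tau_q$ is $b$-invariant, hence $\cE$-measurable, and $\theta\circ T+\tau_q=\theta+\tau_{q_0}$. Taking conditional medians gives $|\tau_q-\chi|\le\chi/4$. Now apply (1).
\end{proof}

\section{Gaussian observations}

\subsection{Definitions}
Let $\cL\subset\cL_{i,j}$ be a lamination, and let $q$ be an adapted norm parallel along $\cL$. Write $\cL^u$, $\cL^\ell$ and $\cL^{u\ell}$ for the sublaminations on which $u$, $\ell$, or both vanish. We allow $V=0$, in which case everything involving $V$ is omitted.

In an atom of $\xi_k^\cL$ with base point $x_0$, the \emph{position} of $x$ is $(u(x_0,x),\ell(x_0,x))\in U\times V(x_0)$. Let $x$ have law $\widehat\mu$. Let $B^U$ and $B^V$ be standard Brownian motions in $U$ and $V(x_0)$, independent of each other and of $x$. Define $\sigma$-algebras
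\begin{align*}
\cU_s&=\sigma\bigl(u(x_0,x)+B^U(e^{-2s'}):s'\le s\bigr),\\
\cV_t&=\sigma\bigl(\ell(x_0,x)+B^V(e^{-2t'}):t'\le t\bigr).
\end{align*}
All entropies $H$ and mutual informations $I$ below are conditioned on some $\xi_k^\cL$. A change of base point moves all positions by one isometry, so it does not affect these quantities.

Let $s<s'$ and $D=B^U(e^{-2s'})-B^U(e^{-2s})$. Let $\cA$ be generated by functions of $x$ and possibly by some $\cV_t$. With $\mathbf h$ denoting differential entropy, the Markov property gives
\begin{equation}\label{channel}
I(x;\cU_{s'}\mid\cA\vee\cU_s)=\mathbf h(D\mid\cA\vee\cU_s)-\mathbf h\bigl(D\mid B^U(e^{-2s})\bigr)\le(s'-s)\dim U.
\end{equation}
The bound comes from dropping the conditioning in the first term. The formula also shows that \emph{the left side decreases as $\cA$ grows}. The same facts hold for $\cV$, and for the two observations together.

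Put $t_n(x)=\sum_{k=1}^n\tau_q(T^{-k}x)$. This function is constant on $\cL$-classes, because $q$ is parallel. Set
\[
\cU^n=\cU_{n\rho},\qquad\cV^n=\cV_{t_n},\qquad\cO^n=\cU^n\vee\cV^n.
\]
By Brownian scaling, $T^{-k}$ carries the joint law of $(x,\xi_m^\cL,\cU^n,\cV^n)_{m,n}$ to that of $(x,\xi_{m-k}^\cL,\cU^{n-k},\cV^{n-k})_{m,n}$. We call this \emph{stationarity}. Finally, define
\[
\mathbf I_\cL(q,n)=\lim_{k\to\infty}I(\cU^n;\cV^n\mid\xi_{-k}^\cL\vee\cO^0).
\]
The observations are independent given $x$. So, with $\cA_k=\xi_{-k}^\cL\vee\cO^0$,
\begin{equation}\label{three}
I(\cU^n;\cV^n\mid\cA_k)=I(x;\cU^n\mid\cA_k)+I(x;\cV^n\mid\cA_k)-I(x;\cO^n\mid\cA_k).
\end{equation}
Each term on the right is bounded and increasing in $k$, so the limit exists.

The limit does not change if $\xi$ is replaced by $\xi'=b^m\xi$. Indeed, by Proposition \ref{LY}(2), for each $k$,
\begin{equation}\label{cofinal}
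\widehat\mu\{x:\xi_{-k}(x)\subset\xi'_{-l}(x)\}\to1\qquad(l\to\infty),
\end{equation}
and likewise with $\xi$ and $\xi'$ exchanged. Each term on the right of \eqref{three} is an average over atoms of uniformly bounded quantities. By monotonicity and \eqref{cofinal}, its limit for $\xi'$ is at least its value for $\xi_{-k}$, and conversely.

\subsection{Information and entropy}

\begin{lemma}\label{lower}
Uniformly over all laminations $\cL'\subset\cL$,
\begin{align*}
I(x;\cU^n\mid\xi^{\cL'}\vee\cO^0)&\ge n\bigl(h(\cL')-h(\cL^u)\bigr)-o(n),\\
I(x;\cV^n\mid\xi^{\cL'}\vee\cO^0)&\ge n\bigl(h(\cL')-h(\cL^\ell)\bigr)-o(n).
\end{align*}
\end{lemma}

\begin{proof}
We prove the first bound; the second is proved in the same way. Replacing $x$ by $\xi_n$ shows that the left side is at least
\[
nh(\cL')-I(\xi_n;\cO^0\mid\xi^{\cL'})-H(\xi_n\mid\xi^\cL\vee\cU^n).
\]
By the chain rule and stationarity, the last entropy is $\sum_{k=1}^nH(\xi_1\mid\xi^\cL\vee\cU^k)$. Together, the $\cU^k$ generate the $U$-position and a noise independent of $x$. So the summands tend to $h(\cL^u)$.

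It remains to show that the middle term is $o(n)$ uniformly. Let $\Omega$ be the set of points whose position in their atom of $\xi^\cL$ has norm at most $R$. Conditioning on $\{\Omega,\Omega^c\}$ costs at most $\log2$. On $\Omega$, the observation $\cO^0$ carries at most $C(R)$ information about $x$. On $\Omega^c$ we bound the information by the entropy of $\xi_n$. By Gibbs' inequality this contributes at most
\[
\int_{\Omega^c}-\log\widehat\mu(\xi_n(x)\mid\xi)\,d\widehat\mu
=\sum_{k=0}^{n-1}\int_{T^{-k}\Omega^c}-\log\widehat\mu(\xi_1(x)\mid\xi)\,d\widehat\mu .
\]
The last integrand is integrable, so the sum is at most $\epsilon n$ once $R$ is large. None of these bounds depends on $\cL'$.
\end{proof}

\begin{corollary}\label{ruelle}
For $i\ge1$ we have $h_{i,j}-h_{i-1,j}\le|\beta_i(a)|\dim\fg^{\beta_i}$. For $i,j\ge1$ we have $h_{i,j}-h_{i,j-1}\le|\lambda_j(a)|\dim V_j$.
\end{corollary}

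\begin{proof}
For the first bound, combine \eqref{channel} with Lemma \ref{lower} for $V=0$ and $\cL'=\cL=\cL_{i,j}$. For the second, take $\cL'=\cL=\cL_{i,j}\vee\cZ_0$, with $\cZ_0$ from Lemma \ref{norms}(2). Since $\int t_n\,d\widehat\mu=n\chi$, we get $h(\cL)-h(\cL^\ell)\le\chi\dim V$. Apply Lemma \ref{factor} and let $h(\cZ_0)\to0$.
\end{proof}

\begin{lemma}\label{upper}
$\lim_{k\to\infty}I(x;\cO^n\mid\xi_{-k}^\cL\vee\cO^0)\le n\bigl(h(\cL)-h(\cL^{u\ell})\bigr)$ for all $n\geq 1$.
\end{lemma}

\begin{proof}
Let $R_k=I(x;\cO^1\mid\xi_k^\cL\vee\cO^0)$, and let $R$ be its limit as $k\to-\infty$. By the chain rule and stationarity, the limit in the statement is $nR$. Since $R_0<\infty$ and $\xi_k^\cL$ increases to the partition into points, $R_k\to0$ as $k\to+\infty$. Therefore
\begin{align*}
I(\xi_m;\cO^m\mid\xi^\cL\vee\cO^0)&=I(x;\cO^m\mid\xi^\cL\vee\cO^0)-I(x;\cO^m\mid\xi_m^\cL\vee\cO^0)\\
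&=\sum_{k=0}^{m-1}(R_{-k}-R_{m-k})=mR+o(m).
\end{align*}
The left side is at most $I(\xi_m;\cO^m\mid\xi^\cL)$. This is at most the information that the exact position gives about $\xi_m$, namely $m(h(\cL)-h(\cL^{u\ell}))$.
\end{proof}

The entropy shared by the coordinates $u$ and $\ell$ is
\[
\Delta_{i,j}=h_{i,j}-h_{i-1,j}-h_{i,j-1}+h_{i-1,j-1}.
\]

\begin{corollary}\label{square}
Let $q$ be adapted and parallel along $\cL_{i,j}\vee\cZ_0$. Then, uniformly over factors $\cZ\supset\cZ_0$,
\[
\mathbf I_{\cL_{i,j}\vee\cZ}(q,n)\ge n\bigl(\Delta_{i,j}-2h(\cZ)\bigr)-o(n).
\]
\end{corollary}

\begin{proof}
Put $\cL=\cL_{i,j}\vee\cZ_0$ and $\cL'=\cL_{i,j}\vee\cZ$. In \eqref{three} for $\cL'$, bound the first two terms by monotonicity and Lemma \ref{lower}. Bound the third by Lemma \ref{upper} for $\cL'$. This gives the lower bound
\[
n\bigl(h(\cL')+h((\cL')^{u\ell})-h(\cL^u)-h(\cL^\ell)\bigr)-o(n).
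\]
Now apply Lemma \ref{factor}.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{proofC}

Let $i$ be the index with $\beta_i=\beta$. Then $b$ acts trivially on $U$.

\begin{proposition}\label{key}
If $\Delta_{i,j}>0$, then $\lambda_j=\beta$.
\end{proposition}

For its proof write $\cL=\cL_{i,j}$ and $\Delta=\Delta_{i,j}>0$.

\subsection{An invariant norm}

\begin{lemma}\label{invariantnorm}
There is a $b$-invariant norm on $V$.
\end{lemma}

\begin{proof}
Suppose not. As $T$ is ergodic and commutes with $b$, there is then no $b$-invariant norm over any $b$-invariant set of positive measure.

Fix an integer $L>4\rho\dim U/\Delta$. Take $q$ and $\cZ_0$ from Lemma \ref{norms}(2), with $h(\cZ_0)\le\Delta/(8L)$. By Corollary \ref{square} there is $n$ such that
\begin{equation}\label{mass}
\mathbf I_{\cL\vee\cZ}(q,n)\ge n\Delta/2\quad\text{whenever }\cZ\supset\cZ_0\text{ and }h(\cZ)\le\Delta/8.
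\end{equation}

Write $(b^m)_*q=q_m=e^{\theta_m}q$. The element $b$ acts on the space $\widehat X\times\R$ of pairs $(x,e^\theta q_x)$ and preserves $d\widehat\mu\,d\theta$. It fixes no nonzero $\psi\in L^2$, since otherwise the median of $|\psi(x,\theta)|^2d\theta$ would define an invariant norm over a set of positive measure. Apply the mean ergodic theorem to the indicator of $\{|\theta|\le2\chi n\}$. It shows that $\widehat\mu\{|\theta_m|\le2\chi n\}\to0$ in the Ces\`aro sense. Now $\theta_m-\theta_{m'}$ has the same law as $\theta_{m-m'}$. Choosing integers at random from a long interval, we find $m_1,\dots,m_L$ such that
\begin{equation}\label{apart}
\widehat\mu\{|\theta_{m_s}-\theta_{m_{s'}}|\le2\chi n\text{ for some }s\ne s'\}\le1/L.
\end{equation}

Let $\cZ=\bigvee_sb^{m_s}\cZ_0$ and $\cL'=\cL\vee\cZ$. Every $q_{m_s}$ is adapted and parallel along $\cL'$. Apply \eqref{mass} to $b^{-m_s}\cZ$ and transport the result by $b^{m_s}$. This map preserves $\cL$ and $u$, and we have seen that $\mathbf I$ does not notice the change of $\xi$. Hence
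\[
\mathbf I_{\cL'}(q_{m_s},n)\ge n\Delta/2\qquad(1\le s\le L).
\]

On a single atom of $\xi_{-k}^{\cL'}$, define $\cV_t$ using $q_{m_1}$, and put $\varphi(t)=I(x;\cU^n\mid\cU^0\vee\cV_t)$. By \eqref{channel}, $\varphi$ is decreasing with values in $[0,n\rho\dim U]$. The numbers $\theta_{m_s}-\theta_{m_1}$ are constant on the atom. The contribution of the atom to $I(\cU^n;\cV^n\mid\xi_{-k}^{\cL'}\vee\cO^0)$, computed with $q_{m_s}$, is the drop of $\varphi$ across an interval. That interval starts at $\theta_{m_s}-\theta_{m_1}$ and has length at most $2\chi n$.

Outside the set in \eqref{apart} the $L$ intervals are disjoint, so the drops sum to at most $n\rho\dim U$. On that set they sum to at most $Ln\rho\dim U$. Integrating and letting $k\to\infty$ gives $Ln\Delta/2\le2n\rho\dim U$. This contradicts the choice of $L$.
\end{proof}

By Lemma \ref{norms}(3), we may now fix a norm $q$ that is $b$-invariant, adapted, and parallel along $\cL$.

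\subsection{Leafwise measures on the quotient}
Let $m_{k,x}$ be the image of the conditional measure on $\xi_{-k}^\cL(x)$ under $y\mapsto(u,\ell)(x,y)\in U\times V(x)$.

Consider the probability space of triples $(x,\phi,z)$. Here $\phi\colon\R^{\dim V}\to V(x)$ is a uniformly random isometry, which we extend by the identity on $U$, and $z\in U\times\R^{\dim V}$ is an independent standard Gaussian vector. We regard $\phi z$ as the noise in $\cO^0$. Let $\cS_k$ be the $\sigma$-algebra of the partition whose atom through $(x,\phi,z)$ is
\[
\bigl\{\bigl(y,\ H_{x,y}\phi,\ z-\phi^{-1}(u,\ell)(x,y)\bigr):y\in\xi_{-k}^\cL(x)\bigr\}.
\]
Thus $\cS_k$ records the atom, a parallel frame, and the noisy position. The $\cS_k$ decrease to a $\sigma$-algebra $\cS_\infty$. By Bayes' formula, the conditional law of the third coordinate given $\cS_k$ is proportional to
\begin{equation}\label{bayes}
e^{-|z'|^2/2}\,d\bigl[(w\mapsto z-\phi^{-1}w)_*m_{k,x}\bigr](z').
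\end{equation}
By the reverse martingale theorem, these laws converge weakly, almost surely, to the conditional law given $\cS_\infty$. So for almost every $x$, suitable multiples of $m_{k,x}$ converge vaguely to a nonzero Radon measure $m_x$. It is unique up to a scalar, and it integrates $e^{-|w|^2}$. Formula \eqref{bayes} holds for $\cS_\infty$ with $m_x$ in place of $m_{k,x}$.

\begin{lemma}\label{equivariance}
We have $m_{Tx}\propto T_*m_x$ and $m_{bx}\propto b_*m_x$. For $(x,y)\in\cL$, the map $w\mapsto(u,\ell)(x,y)+H_{y,x}w$ sends $m_y$ to a multiple of $m_x$.
\end{lemma}

\begin{proof}
We have $m_{k,Tx}=T_*m_{k+1,x}$. The map in the statement sends $m_{k,y}$ to $m_{k,x}$ for large $k$. Finally, $b$ acts on triples, preserving the measure and $z$. It carries $\cS_k$ to the corresponding $\sigma$-algebra for $b\xi$. By \eqref{cofinal} it preserves $\cS_\infty$ modulo null sets. Hence the conditional law of $z$ given $\cS_\infty$ is $b$-invariant, which is the remaining claim.
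\end{proof}

\begin{lemma}\label{product}
If $\chi\ne\rho$, then $m_x$ is a product measure on $U\times V(x)$ for almost every $x$.
\end{lemma}

\begin{proof}
Normalize $e^{-|w|^2}m_x$ to be a probability measure, and take its class modulo the compact group $\mathrm O(\dim V)$. This is a $b$-invariant function of $x$ with values in a countably separated space. It is therefore $\cE$-measurable, and so constant on $\cL$-classes.

Let $S_x$ be the closed subgroup of $U\times\mathrm{Isom}(V(x))$ that preserves $m_x$ up to a scalar; here $U$ acts by translations. By the previous paragraph and Lemma \ref{equivariance}, the orbit $S_x\cdot0$ contains $(u,\ell)(x,y)$ for all $y\in\cL(x)$. The action is proper, so this orbit is a closed embedded submanifold. It supports every $m_{k,x}$, and hence $m_x$.

The Lie algebras of the groups $S_x$ form a $T$-invariant measurable subbundle of $U\oplus V\oplus\mathfrak{so}(V)$. The three summands have the distinct Lyapunov exponents $-\rho$, $-\chi$ and $0$. By Oseledets' theorem the subbundle splits as $U_x\oplus V_x\oplus\mathfrak k_x$, and $\mathfrak k_x$ preserves $V_x$. So the component of $S_x\cdot0$ through $0$ is $U_x\times V_x$.

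The distance from $0$ to the rest of the orbit is positive. If finite, it shrinks by a definite factor under $T$. By Poincar\'e recurrence it is infinite, so the orbit is connected. Thus $m_x$ is supported on $U_x\times V_x$, and is preserved up to scalars by all translations of this space. It is therefore Lebesgue measure times the exponential of a linear function, which is a product measure.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose $\lambda_j\ne\beta$. Then $\chi\ne\rho$ by the choice of $a$. Fix $n$. Let $D_U$ and $D_V$ be the increments of the two noises between $\cO^0$ and $\cO^n$, read in the frame $\phi$. By \eqref{channel} and \eqref{three},
\[
\mathbf I_\cL(q,n)=\lim_{k\to\infty}I(D_U;D_V\mid\cS_k)=I(D_U;D_V\mid\cS_\infty).
\]
For the last equality, note that $I(D;\cS_0)$ is finite for $D=D_U$, $D_V$ and $(D_U,D_V)$. Finite mutual information is continuous along decreasing $\sigma$-algebras, by the reverse martingale theorem.

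By Lemma \ref{product} and \eqref{bayes}, the components $z_U,z_V$ of $z$ are independent given $\cS_\infty$. The variables $D_U$ and $D_V$ arise from $z_U$ and $z_V$ by scaling and adding independent Gaussian vectors. The coefficients depend only on $n\rho$ and on $t_n$, which is $\cS_\infty$-measurable. Hence $\mathbf I_\cL(q,n)=0$ for all $n$. But Corollary \ref{square}, with trivial factors, gives $\mathbf I_\cL(q,n)\ge n\Delta-o(n)$. This is a contradiction.
\end{proof}

\subsection{Conclusion of the proof}
Since $N_i\subset N_Q^-$ and $\mu$ is $Q$-separated, the classes of $\cL_{i,0}$ are points. So $h_{i,0}=h_{i-1,0}=0$. By \eqref{top}, the first inequality in Corollary \ref{ruelle} is an equality for $j=J$. Hence
\[
|\beta(a)|\dim\fg^\beta=h_{i,J}-h_{i-1,J}=\sum_{j=1}^J\Delta_{i,j}.
\]
By Proposition \ref{key}, only terms with $\lambda_j=\beta$ can be positive. For these, Corollary \ref{ruelle} gives $\Delta_{i,j}\le h_{i,j}-h_{i,j-1}\le|\beta(a)|\dim V_j$. The sum is therefore at most $|\beta(a)|\dim E_\beta$. This proves Theorem \ref{C}.\qed

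\section{Volume-preserving actions: proof of Theorem \ref{D}}

Let $\vol$ be the invariant volume, normalized to have mass one. Fix a smooth background metric $g^0$ on $M$.

\subsection{Exponential tails}
The inner products on $T_pM$ form a symmetric space of nonpositive curvature. The distance between two of them is the Euclidean norm of the vector of logarithms of their relative singular values. For an invariant measurable metric $g$, put $F(p)=d(g_p,g_p^0)$. Then
\begin{equation}\label{derivative}
\|D_p\alpha(\gamma)\|\le e^{F(p)+F(\alpha(\gamma)p)}.
\end{equation}

\begin{lemma}\label{tails}
The invariant metric can be chosen so that $\vol\{F>s\}\le Ce^{-cs}$ for some $c>0$ and all $s$.
\end{lemma}

\begin{proof}
Fix a finite symmetric generating set of $\Gamma$. The generators move $g^0$ by at most some $C_0>0$ at each point, so they change $F$ by at most $C_0$. By property (T) there is $k_0>0$ with $\max_\gamma\|\gamma\zeta-\zeta\|\ge k_0\|\zeta\|$. Here $\gamma$ runs over the generators, and $\zeta$ is any vector perpendicular to the invariant vectors in an orthogonal representation. Let $\mathcal I$ be the $\sigma$-algebra of $\Gamma$-invariant sets.

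We first use the concentration argument of Gromov and Milman \cite{GM}. Suppose $\vol(F>s_0\mid\mathcal I)\le1/2$ on some $M'\in\mathcal I$. Put $B_k=M'\cap\{F>s_0+kC_0\}$. Each generator maps $B_{k+1}$ into $B_k$. Taking $\zeta=1_{B_{k+1}}-\vol(B_{k+1}\mid\mathcal I)$ gives
\begin{equation}\label{concentration}
2\vol(B_k\smallsetminus B_{k+1})\ge\tfrac12k_0^2\vol(B_{k+1}),\quad\text{so}\quad\vol(B_k)\le(1+k_0^2/4)^{-k}.
\end{equation}
In particular, $M$ is a countable disjoint union of invariant sets $M'$ on which $F\in L^2$.

Fix one such $M'$. The metrics on it at finite $L^2$-distance from $g^0$ form a complete $\mathrm{CAT}(0)$ space. The invariant ones form a nonempty closed convex subset. Replace $g$ on $M'$ by the point of this subset nearest to $g^0$, and put $\zeta=\exp_g^{-1}(g^0)$. Then $|\zeta|=F$. The group $\Gamma$ acts orthogonally on the $L^2$ fields of tangent vectors at $g$. Since $\exp_g^{-1}$ is $1$-Lipschitz, $|\gamma\zeta-\zeta|\le C_0$ pointwise for each generator $\gamma$.

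If $\eta$ is an invariant field, the metrics $\exp_g(t\eta)$ are invariant. The first variation formula then gives $\zeta\perp\eta$. Hence $1_{M''}\zeta$ is perpendicular to all invariant fields, for every invariant $M''\subset M'$. So $k_0^2\int_{M''}F^2\le C_0^2\vol(M'')$. Doing this on each $M'$, we obtain $\vol(F>2C_0/k_0\mid\mathcal I)\le1/4$ on all of $M$. Now apply \eqref{concentration} with $M'=M$.
\end{proof}

Fix this metric, and extend $F$ to $X=\mathfrak F\times M$ by $F([g,p])=F(p)$. Let $m_X$ be the product of the Haar measure and $\vol$. It is $G$-invariant.

\subsection{Volume of Bowen balls}
Suppose Theorem \ref{D} fails. Then there is $a\in A$ at which all extra exponents vanish but some root in $\Sigma_Q$ does not. From now on $T$ and $f^n$ refer to this $a$, which need not be ergodic. Volume is preserved, so the fiberwise exponents sum to zero. By Theorem \ref{C},
\begin{equation}\label{balance}
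\Lambda:=\sum_{\lambda(a)>0}\lambda(a)\dim E_\lambda
=\sum_{\substack{\beta\in\Sigma_Q\\ \beta(a)>0}}\beta(a)\dim\fg^\beta
=\sum_{\substack{\beta\in\Sigma_Q\\ \beta(a)<0}}|\beta(a)|\dim\fg^\beta>0.
\end{equation}
Let $\chi_0$ be the least positive value of an exponent at $a$. We need a standard estimate from Pesin theory.

\begin{lemma}\label{bowen}
There is $C_1$ with the following property. Let $0<\epsilon<\chi_0/10$. For $\mu$-almost every $[g,p]$ and all large $n$, the set of $p'\in M$ with
\[
d(f^kp,f^kp')\le e^{-\epsilon n}\quad(0\le k\le n),\qquad\|D_{p'}f^n\|\ge e^{\chi_0n/2}
\]
has volume at least $e^{-n(\Lambda+C_1\epsilon)}$.
\end{lemma}

\begin{proof}
Split $T_{f^kp}M=E_k^u\oplus E_k^{cs}$ according to whether $\lambda(a)>0$ or $\lambda(a)\le0$. Use the maximum of Lyapunov norms on the summands. Then $Df_k$ expands $E^u$ by at least $e^{\chi_0-\epsilon}$, and $E^{cs}$ by at most $e^\epsilon$. For large $n$ and $k\le n$, these norms are within a factor $e^{\epsilon n}$ of the Riemannian norm, and $\|f_k\|_{C^{1+\kappa}}\le e^{\epsilon n}$.

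Put $\delta=e^{-6\epsilon n/\kappa}$. Write $f_k$ in exponential charts, and cut off its nonlinear part outside the $\delta$-ball. We get globally defined maps whose nonlinear parts have derivative at most $e^{-\epsilon n}$. They and their derivatives preserve and expand the cone $|v^{cs}|\le|v^u|$.

For $w\in E_0^{cs}$, let $\Psi_w(v)$ be the $E_n^u$-component of the $n$th iterate of $v+w$. By the cone condition, $\Psi_w\colon E_0^u\to E_n^u$ is a diffeomorphism. It expands by at least $e^{(\chi_0-2\epsilon)n}$, and its Jacobian is at most $e^{n(\Lambda+O(\epsilon))}$.

Suppose $|w|\le\delta e^{-2\epsilon n}$ and $|\Psi_w(v)|\le\delta$. Then the orbit of $v+w$ stays in the $\delta$-balls up to time $n$. Indeed, while it is outside the cone its norm grows by at most $e^{2\epsilon}$ per step, and once it is inside the cone its norm increases until time $n$. These points satisfy both conditions, and Fubini's theorem gives the volume bound.
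\end{proof}

\subsection{Counting translates}
Let $U^+$ and $U^-$ be the subgroups of $N_Q^-$ expanded by $a$ and by $a^{-1}$. Give them right-invariant metrics. Choose $R>1$ so that conjugation by $a^{\pm1}$ is $R$-Lipschitz on both. Choose $C_2$ so that a ball of radius $R$ is covered by $C_2$ sets of diameter less than $1$. Let $\mathbb A\subset N_Q^-$ be the union of the two compact annuli $\{u\in U^\pm:1\le d(u,\1)\le R\}$.

Put $s=\chi_0/5$, and take $c$ from Lemma \ref{tails}. Fix $0<\epsilon<\chi_0/10$ with $(C_1+1)\epsilon<cs$. Then fix $\theta\in(0,1)$ so small that, for large $n$,
\begin{equation}\label{theta}
C_2^{\theta n}\sum_{k\le\theta n}\binom{n+1}{k}\le e^{\epsilon n}.
\end{equation}
Choose a compact set $\cK\subset S$ with $\mu(\cK)>1-\theta/10$. Since $\mathbb A\cK\cap\cK=\emptyset$, there is a relatively compact open set $O\supset\cK$ with $\mathbb AO\cap O=\emptyset$.

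Let $Z_n$ be the set of $z=[g,p']\in O\cap T^{-n}O$ such that $\|D_{p'}f^n\|\ge e^{\chi_0n/2}$ and $T^kz\in O$ for all but at most $\theta n$ values of $k\in[0,n]$.

For large $n$, Markov's inequality gives a set of $x$ of $\mu$-measure at least $1/2$ with three properties: $x\in\cK\cap T^{-n}\cK$; $T^kx\in\cK$ for all but at most $\theta n$ values of $k\in[0,n]$; and the conclusion of Lemma \ref{bowen} holds at time $n$. For large $n$, the sets that the lemma attaches to these $x$ lie in $Z_n$. As $\mu$ projects to the Haar measure,
\begin{equation}\label{big}
m_X(Z_n)\ge\tfrac12e^{-n(\Lambda+C_1\epsilon)}.
\end{equation}

\begin{lemma}\label{count}
Let $B$ be the open ball of radius $1/2$ about $\1$ in $U^+$. For large $n$ and every $z\in X$, the set $\{u\in B:uz\in Z_n\}$ has Haar measure at most $Ce^{-n(\Lambda-\epsilon)}$. The same holds with $U^-$ and $T^nZ_n$ in place of $U^+$ and $Z_n$.
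\end{lemma}

\begin{proof}
Fix a set of at most $\theta n$ exceptional times. Consider those $u\in B$ with $T^kuz\in O$ at all other times $k\in[0,n]$. Write $u_k=a^kua^{-k}$, so that $T^kuz=u_kT^kz$. For two such elements and a non-exceptional $k$, we have $u_k'u_k^{-1}\notin\mathbb A$.

By induction on $k$, divide these elements into pieces within which $d(u_k,u_k')<1$. At $k=0$ one piece suffices. At the next time, the distances within a piece are less than $R$. If that time is not exceptional, they are therefore less than $1$. If it is exceptional, we cut each piece into at most $C_2$ pieces.

At time $n$ there are at most $C_2^{\theta n}$ pieces. By \eqref{balance}, conjugation by $a^n$ multiplies the Haar measure of $U^+$ by $e^{n\Lambda}$. So each piece has measure at most $Ce^{-n\Lambda}$. Sum over the sets of exceptional times, using \eqref{theta}. For the second assertion, use $a^{-1}$ and the last equality in \eqref{balance}.
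\end{proof}

\subsection{Conclusion of the proof}
Let $Z'=\{z\in Z_n:F(z)>sn\}$. By invariance of $m_X$ and Lemma \ref{count},
\[
|B|\,m_X(Z')=\int_X\bigl|\{u\in B:uz\in Z'\}\bigr|\,dm_X(z)\le Ce^{-n(\Lambda-\epsilon)}\,m_X(B^{-1}Z'),
\]
where $|\cdot|$ is Haar measure. Since $O$ is relatively compact, \eqref{len} shows that $F>sn-C$ almost everywhere on $B^{-1}Z'$. Lemma \ref{tails} then gives
\[
m_X(Z')\le Ce^{-n(\Lambda-\epsilon+cs)}.
\]
The second part of Lemma \ref{count} gives the same bound for $\{z\in Z_n:F(T^nz)>sn\}$.

By \eqref{big} and the choice of $\epsilon$, both sets have measure $o(m_X(Z_n))$. So for large $n$, a subset of $Z_n$ of positive measure satisfies $F(z)\le sn$ and $F(T^nz)\le sn$. On this subset \eqref{derivative} gives $\|D_{p'}f^n\|\le e^{2\chi_0n/5}$. This contradicts the definition of $Z_n$ and proves Theorem \ref{D}.\qed

\appendix
\section{Numerology}\label{table}

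The following simple Lie algebras satisfy $n(G)\le w(G)$. Theorems \ref{A} and \ref{B} thus give all of Conjecture \ref{conj} for them. The values of $v(G)$ and $n(G)$ are those tabulated in \cite[Appendix A]{BFH3}, and the first two rows were known. We take $2\le p\le q$.

\begin{center}\small
\begin{tabular}{llccc}
$\fg$ & range & $v(G)$ & $n(G)$ & real rank\\ \hline
$\mathfrak{sl}(n,\R)$ & $n\ge3$ & $n-1$ & $n$ & $n-1$\\
$\mathfrak{sp}(2n,\R)$ & $n\ge2$ & $2n-1$ & $2n$ & $n$\\
$\mathfrak{so}(p,q)$ & $p+q\ge7$, or $(2,4)$ & $p+q-2$ & $p+q$ & $p$\\
$\mathfrak{sl}(n,\C)$ & $n\ge3$ & $2n-2$ & $2n$ & $n-1$\\
$\mathfrak{sp}(2n,\C)$ & $n\ge2$ & $4n-2$ & $4n$ & $n$\\
$\mathfrak{so}(n,\C)$ & $n\ge8$ & $2n-4$ & $2n$ & $\lfloor n/2\rfloor$\\
$\mathfrak{su}(p,q)$ & $p\ge3$ & $2(p+q)-3$ & $2(p+q)$ & $p$\\
$\mathfrak{sl}(n,\mathbb H)$ & $n\ge5$ & $4n-4$ & $4n$ & $n-1$\\
$\mathfrak{sp}(p,q)$ & $p\ge5$ & $4(p+q)-5$ & $4(p+q)$ & $p$\\
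$\mathfrak{so}^*(2n)$ & $n\ge14$ & $4n-7$ & $4n$ & $\lfloor n/2\rfloor$\\
split $\mathfrak g_2$ & & $5$ & $7$ & $2$\\ \hline
\end{tabular}
\end{center}

For $\mathfrak{so}(p,q)$ with $p+q\ge7$ one has $d(G)=p+q-1$, which gives Theorem \ref{sample}.

\end{document}
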